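\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\sC}{\mathcal C}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tp}{top}

\title{A noetherian local ring of infinite Krull dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

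\begin{document}

\begin{abstract}
We construct a left and right noetherian local domain $R$, with maximal ideal $\n$, which has an infinite descending chain of prime ideals. Thus a noetherian local ring need not have finite Krull dimension. The Hilbert--Samuel function of $R$ grows faster than any polynomial, and $\Ext^i_R(R/\n,R)=0$ for all $i$.

The ring $R$ lies in the completed enveloping algebra of a Lie algebra of vector fields on the plane, with coefficients in a free skew field. It is obtained by repeatedly adjoining generic solutions of linear equations.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a local ring, with Jacobson radical $\n$ and residue division ring $K=R/\n$, and suppose that $R$ is noetherian; for us this always means noetherian on both sides. If $R$ is commutative, then the Hilbert--Samuel function $N\mapsto \operatorname{length}R/\n^N$ is eventually polynomial, the Krull dimension of $R$ is finite, and so is the depth $\inf\{i\mid \Ext^i_R(K,R)\neq0\}$. In this paper we show that all three statements fail without commutativity. In Theorem~\ref{thm:main} we give a noetherian local domain of infinite depth which has an infinite descending chain of completely prime ideals and satisfies
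\[
\sum_{i\ge0}\dim_K(\n^i/\n^{i+1})\,t^i=\prod_{i\ge1}(1-t^i)^{-(2i+4)}.
\]

The finiteness of the Krull dimension of noetherian local rings is an old question. It is tied to the descending chain condition on prime ideals, one of the test problems in the appendix to \cite{GW}. Local rings which are noetherian on only one side have long been known to behave badly \cite{Jategaonkar}. In the two-sided case, a noetherian ring with an infinite descending chain of primes has recently appeared in \cite{FullyPrime}, but that ring is primitive, so its Jacobson radical is zero. Jacobson's conjecture has also recently been disproved \cite{Jacobson}; our ring, by contrast, has $\bigcap_N\n^N=0$. As for growth, Stephenson and Zhang \cite{SZ} proved that noetherian connected graded algebras grow subexponentially, and their argument applies to the Hilbert--Samuel function of a noetherian local ring. This left open whether the growth must be polynomial. Our example settles the local case.

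We now describe the construction. Let $\kk$ be a field of characteristic zero, and let $L$ be the Lie algebra of polynomial vector fields on the plane which vanish to second order at the origin. Its enveloping algebra $U$ has intermediate growth, as in \cite{Smith}, and its nilpotent factor Lie algebras give an infinite descending chain of primes. By a theorem of Feigin, Kanel-Belov and Khoroshkin \cite{FKK}, the trivial $U$-module has a resolution by finitely generated free modules. However, $U$ is not noetherian, and it is conjectured in \cite{SW} that the same is true for every infinite-dimensional Lie algebra. We therefore complete $U$ and take a generic subring of the completion, in the spirit of Heitmann's constructions in commutative algebra \cite{Heitmann}.

The main difficulty is that the subring must be an Ore domain. For this we need an analogue of Stafford's theorem \cite{Stafford} that torsion modules over Weyl algebras are cyclic, and we cannot use noetherian induction to prove it. Instead we take the generic coefficients from a free skew field. A form of Flanders' lemma then controls the failure of a generic map to be surjective by a {\em two-sided} ideal of $U$, and we bound this ideal using an estimate for the homology of finite-dimensional $U$-modules.

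The estimate is Proposition~\ref{prop:negligible}, and Section~\ref{sec:tame} contains the facts we need about the completion. We build $R$ in Section~\ref{sec:generic}. The analogue of Stafford's theorem is Lemma~\ref{lem:key}; we use it in Proposition~\ref{prop:good} to control all finitely presented $R$-modules, and deduce in Proposition~\ref{prop:noeth} that $R$ is noetherian.

\section{Finite-dimensional modules over Lie algebras of vector fields}\label{sec:lie}

The aim of this section is to bound the homology of a finite-dimensional $U$-module in terms of its coinvariants. Unadorned tensor products are over $\kk$.

Let $W_i\subset\Der\kk[x,y]$ be the space of vector fields whose coefficients are homogeneous of degree $i+1$, so that $\dim W_i=2i+4$. For $n\ge1$ put $L_n=\bigoplus_{i\ge n}W_i$, and let $L=L_1$ and $U=U(L)=\bigoplus_i U_i$. Each $I_n=L_nU$ is an ideal of $U$, with factor $U(L/L_n)$. We have
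\begin{equation}\label{eq:bracket}
[x^{i+1}\partial_x,x^ay^b\partial_x]=(a-i-1)x^{a+i}y^b\partial_x,\qquad
[x^{i+1}\partial_x,x^ay^b\partial_y]=a\,x^{a+i}y^b\partial_y,
\end{equation}
as well as $[xy\partial_x,x^3\partial_x]=2x^3y\partial_x$ and $[x^2\partial_y,xy\partial_x]=x^3\partial_x-2x^2y\partial_y$. These formulae, and those with $x$ and $y$ exchanged, show that $L$ is generated by $W_1$.

Write $u_i=\dim U_i$, so that $\sum u_it^i=\prod_{i\ge1}(1-t^i)^{-(2i+4)}$. The sequence $u_i$ is nondecreasing and grows faster than any polynomial. It grows subexponentially, since the product converges for $|t|<1$. Hence for every $c$,
\begin{equation}\label{eq:folner}
\limsup_{N}u_{N-c}/u_N=1,
\end{equation}
and the same holds for the dimensions of the modules $X_N=U/U_{\ge N}$.

We rely on the following case of a conjecture of Gelfand.

\begin{theorem}\label{thm:FKK}
{\rm(\cite{FKK})} For all $n\ge1$ and $j\ge0$, the space $H_j(L_n,\kk)$ is finite-dimensional. Equivalently, $\kk$ has a graded resolution by finitely generated free $U(L_n)$-modules.
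\end{theorem}

In particular, $L_n$ is generated in degrees at most some $c=c(n)$, and so
\begin{equation}\label{eq:powers}
I_{cj}\subseteq I_n^j\quad\text{for all }j\ge1.
\end{equation}
The next lemma is a standard depth argument; compare \cite{FHT}.

\begin{lemma}\label{lem:depth}
We have $H^j(L_n,U)=0$ for all $n\ge1$ and $j\ge0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:FKK}, the cohomology of each $L_m$ commutes with direct sums. So we may replace $U$ by $U(L_n)$. Let $m>n$ and $\mathfrak g=L_n/L_m$. The coaction $U(L_n)\to U(L_n)\otimes U(\mathfrak g)$ makes $H^q(L_m,U(L_n))$ a Hopf module over $U(\mathfrak g)$, and so a free module. Free modules have no $\mathfrak g$-cohomology in degrees below $\dim\mathfrak g$. By the Hochschild--Serre spectral sequence, $H^j(L_n,U(L_n))=0$ for $j<\dim\mathfrak g$. Now let $m\to\infty$.
\end{proof}

A {\em test module} is a finite-dimensional $U$-module $X$ which is killed by $U_{\ge N}$ for some $N$. We work with left modules, and the antipode transfers everything to right modules. Put $\tp_m(X)=\dim X/I_mX$. A function $\nu$ of test modules is {\em negligible} if for each $\epsilon>0$ there are $m$ and $C$ such that
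\[
|\nu(X)|\le\epsilon\dim X+C\tp_m(X)\quad\text{for all }X.
\]
If $\nu$ also depends on a choice of submodules or homomorphisms, we require this bound to be uniform in the choice.

\begin{proposition}\label{prop:negligible}
For all $n$ and $j$, the function $\dim H_j(L_n,X)$ is negligible.
\end{proposition}

\begin{proof}
Otherwise there are $\epsilon_0>0$ and test modules $Y_i$ with $\dim H_j(L_n,Y_i)>\epsilon_0\dim Y_i+i\tp_i(Y_i)$. By Theorem~\ref{thm:FKK} the left side is $O(\dim Y_i)$, so $\tp_m(Y_i)/\dim Y_i\to0$ for every $m$.

Fix a nonprincipal ultrafilter $\omega$. For a sequence $V=(V_i)$ of vector spaces with $\dim V_i=O(\dim Y_i)$, put $\ell(V)=\lim_\omega\dim V_i/\dim Y_i$. We work in the abelian category of such sequences modulo those with $\ell=0$. The algebra $U$ acts on $Y=(Y_i)$, and $Y=I_mY$ for every $m$. Here $I_mY$ is the sum of the images of a finite generating set of $L_m$. Let $P$ be a resolution of the right $U(L_n)$-module $\kk$ by finitely generated free modules. It suffices to prove that $P\otimes_{U(L_n)}Y$ is exact, since its $j$th homology has $\ell\ge\epsilon_0$.

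The elements $h=y^{n+1}\partial_x$ and $h'=x^{n+1}\partial_y$ of $L_n$ are locally ad-nilpotent on $U$. The intersection $Y^h=\bigcap_Nh^NY$ exists and has $\ell(Y^h)=\inf_N\ell(h^NY)$: it is represented by $(h^{N(i)}Y_i)$, where $N(i)\to\infty$ sufficiently slowly along $\omega$. Since $\ell(h^{N+1}Y/hY^h)\le\ell(h^NY/Y^h)\to0$, the element $h$ acts surjectively, and so bijectively, on $Y^h$. For each $u\in U$ there is $c$ with $uh^{N+c}\in h^NU$ for all $N$, so $Y^h$ is $U$-stable. The powers of $h$ form an Ore set in $U(L_n)$, and $P$ becomes contractible when $h$ is inverted. Thus $P\otimes_{U(L_n)}Y^h$ is exact. Repeat this argument for $h'$ acting on $Y/Y^h$. We are left with a factor $Z$ of $Y$ such that $\ell(h^NZ)\to0$ and $\ell(h'^NZ)\to0$, and we will show that $Z=0$.

Let $G_a=y^a\Der\kk[x,y]$ for $a\ge2$. From
\[
[h,f\partial_x+g\partial_y]=(y^{n+1}f_x-(n+1)y^ng)\partial_x+y^{n+1}g_x\partial_y
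\]
we get $[h,G_a]\supseteq G_{a+n+2}$. So for each $N$ we have $L_M\subseteq(\ad h)^{2N}L+(\ad h')^{2N}L$ when $M$ is large. As $(\ad h)^{2N}L\subseteq h^NU+Uh^N$, every $g\in L_M$ satisfies $\ell(gZ)\le2\ell(h^NZ)+2\ell(h'^NZ)$. Therefore
\begin{equation}\label{eq:deep}
\sup\{\ell(gZ)\mid g\in L_M\}\to0\quad\text{as }M\to\infty.
\end{equation}

Let $\epsilon>0$. Choose $a$ so large that each of $x^a\partial_x$, $x^{a+1}\partial_x$, $y^a\partial_y$, $y^{a+1}\partial_y$ has $\ell(gZ)<\epsilon$. The Lie algebra they generate contains $x^{i+1}\partial_x$ and $y^{i+1}\partial_y$ for all $i\ge i_0$, say. Next take the fields $x^My^b\partial$ and $x^by^M\partial$, for $0\le b\le i_0$ and $\partial\in\{\partial_x,\partial_y\}$. By \eqref{eq:deep} we may choose $M$ so that the sum of $\ell(gZ)$ over these fields is less than $\epsilon$. By \eqref{eq:bracket}, the Lie algebra generated by all the chosen fields contains $x^My^b\partial$ for every $b$, and hence every monomial field of large $x$-degree. By symmetry it contains some $L_m$. So $Z=I_mZ$ is the sum of the images of the chosen fields, and $\ell(Z)<5\epsilon$.
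\end{proof}

\begin{corollary}\label{cor:sub}
Let $\nu$ be negligible and fix $r$. If $Y$ is a subquotient of $X^r$, or the dual of one, then $\nu(Y)$ is negligible as a function of $X$.
\end{corollary}

\begin{proof}
It is enough to treat $\nu=\tp_n$. Direct sums and factors are clear. For $Y\subseteq X$ we have $\tp_n(Y)\le\tp_n(X)+\dim H_1(L_n,X/Y)$, and Proposition~\ref{prop:negligible} applies to $X/Y$. Finally, $\tp_n(X^*)=\tp_n(X^{L_n})$, and $X^{L_n}$ is a submodule of $X$.
\end{proof}

\section{Tame modules over the completed enveloping algebra}\label{sec:tame}

Let $F$ be a division $\kk$-algebra, and let $\Lambda=\Lambda_F=\prod_iU_i\otimes F$. This is a complete local domain whose maximal ideal $\m$ has powers $\m^N=\prod_{i\ge N}U_i\otimes F$. By the Mittag-Leffler argument, finitely generated submodules of $\Lambda^p$ are closed. If $F\subseteq F'$, then $\Lambda_F$ is a direct summand of $\Lambda_{F'}$ on either side. So enlarging $F$ does not affect the solvability of a one-sided linear system.

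The ideal $J_n=L_n\Lambda=\Lambda L_n$ is finitely generated on each side, and $\Lambda/J_n$ is a noetherian domain since its associated graded ring is $U(L/L_n)\otimes F$. Call a $\Lambda$-module {\em tame} if it is finitely generated and killed by some $J_n$. Tame modules are noetherian and finitely presented. They are closed under submodules and factors, and by \eqref{eq:powers} under extensions.

A {\em standard complex} is a sequence of finite matrices over $\Lambda$, with successive products zero, which is either a free resolution of a tame right module when acting on columns, or a free resolution of a tame left module when acting on rows. We extend it by empty matrices at the end. Adjacent matrices $d,e$, in the order for which $de=0$, form a {\em consecutive pair} $(d,e)$. Unless we say otherwise, matrices act on columns and dimensions are those of right vector spaces. For a test module $X$, the space $X\otimes F$ is a $(\Lambda,F)$-bimodule.

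\begin{lemma}\label{lem:standard}
The following statements and their mirror images hold.
\begin{enumerate}
\item Every finite presentation of a tame module extends to a standard complex. Standard complexes remain standard when $F$ is enlarged.
\item A standard complex which resolves a right module is exact on rows.
\item For each matrix $e$ in a standard complex there is $c$ such that, for all $N\ge c$, the elements of $\im e$ with entries in $\m^N$ lie in $(\im e)\m^{N-c}$.
\item For each consecutive pair $(d,e)$, the dimension of $\ker d/\im e$, computed on columns with entries in $X\otimes F$, is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be a tame right module with $MJ_n=0$. Then $\gr M$ is finitely generated over the noetherian ring $(U/I_n)\otimes F$. By Theorem~\ref{thm:FKK}, it has a graded resolution by finitely generated free $U\otimes F$-modules. Lemma~\ref{lem:depth} gives $\Ext^*_U(U/I_n,U)=0$, and so $\Ext^*_{U\otimes F}(\gr M,U\otimes F)=0$ by change of rings.

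Since $\Lambda$ is complete, the graded resolution lifts to a filtered free resolution $P$ of $M$ (see \cite{LVO}). Both $P\to M\to0$ and $\Hom(P,\Lambda)$ have exact associated graded complexes, so they are strictly exact, also after enlarging $F$. Over a local ring, any two resolutions of $M$ by finitely generated free modules become isomorphic on adding split exact complexes. Together with Schanuel's lemma, this proves (1)--(3).

For a resolution of $M$, part (4) follows from Proposition~\ref{prop:negligible} and the spectral sequence
\[
\Tor_p^{\Lambda/J_n}(M,H_q(L_n,X)\otimes F)\Rightarrow\Tor^\Lambda_{p+q}(M,X\otimes F).
\]
For a resolution of a left module, the homology on columns over $X\otimes F$ is dual to the homology on rows over $F\otimes X^*$. So we apply the mirror image of the first case, and Corollary~\ref{cor:sub}.
\end{proof}

We will recognise tame modules by the following criterion.

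\begin{lemma}\label{lem:log}
Let $M$ be a finitely presented right $\Lambda$-module. Suppose there are $n$ and $C$ such that $MJ_n^j\subseteq M\m^N$ whenever $N\ge2$ and $j\ge C\log N$. Then $M$ is tame.
\end{lemma}

\begin{proof}
By \eqref{eq:powers} we have $MW_i\subseteq M\m^{i+1}$ for large $i$. As $\gr M$ is generated in degree zero, it is a finitely generated module over $U(L/L_m)\otimes F$ for some $m$. It follows that $M$ is noetherian, and that on every subquotient $M'$ the induced and $\m$-adic filtrations agree up to a bounded shift. For $M'\neq0$, the Hilbert series of $\gr M'$ gives
\[
H_{M'}(N):=\dim_FM'/M'\m^N\sim\mu N^\delta,
\]
where $\delta$ is an integer and $\mu>0$ lies in a fixed discrete subgroup of $\mathbb Q$. These leading terms are additive on exact sequences.

Suppose that $MJ_n^j\ne0$ for all $j$, and choose $M'=MJ_n^j$ with $(\delta,\mu)$ lexicographically least. Then $M''=M'/M'J_n$ has $H_{M''}(N)=O(N^{\delta-1})$. By the hypothesis and the bounded shift, $M'J_n^i\subseteq M'\m^N$ for some $i=O(\log N)$.

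Let $\theta_1,\dots,\theta_r$ be homogeneous elements, in order of degree, giving a basis of $U(L_n)$ modulo the $i$th power of its augmentation ideal. Modulo $J_n^i+\sum_{b>a}\theta_b\Lambda$, the element $\theta_a$ is central and killed by $J_n$. So $M'/M'J_n^i$ has a filtration with $r$ factors, each an image of $M''$. With $c$ as in \eqref{eq:powers}, we have $r\le\dim U_{\le ci}=N^{o(1)}$. Hence $H_{M'}(N)\le N^{\delta-1+o(1)}$, a contradiction.
\end{proof}

\section{Generic solutions of linear equations}\label{sec:generic}

In this section we construct $R$. Each new element will be realised twice, once in some $\Lambda_F$ and once in a division ring, and we compare the ranks of matrices in the two realisations.

Let $F_0$ be a division $\kk$-algebra and $T$ a countably infinite set. The coproduct $F_0\sqcup_\kk\kk\langle T\rangle$ is a fir, and universally inverting its full matrices gives a division ring $F$ containing it \cite{Cohn}. We call $F$ the {\em free extension} of $F_0$. Derivations into $F$-bimodules extend to the universal localisation, since they are homomorphisms to trivial square-zero extensions of $F$. So for each $t\in T$ there is a derivation
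\[
\partial_t:F\to F\otimes F,\qquad\partial_t(t)=1\otimes1,
\]
which vanishes on $F_0$ and on the other variables. These are the free difference quotients of \cite{Voiculescu}. Applying $\partial_t$ shows that an element of $F_0$ which commutes with $t$ lies in $\kk$, and that $T$ is linearly independent over $F_0$ on either side.

The next lemma is a noncommutative form of an observation of Flanders \cite{Flanders}; see \cite{FR,MSY} for closely related results on linear matrices over free fields.

\begin{lemma}\label{lem:flanders}
Let $B=B_0+\sum_tB_t\,t\,C_t$ be a finite sum, where $B_0,B_t,C_t$ are matrices over $F_0$. Let $v$ be a column over $F$ with $Bv=0$. For each $t$ and each $\kk$-linear map $\lambda:F\to\kk$, we have $B_t\lambda(C_tv)=Bv'$ for some $v'$ which satisfies every homogeneous linear equation over $F_0$ that $v$ satisfies.
\end{lemma}

\begin{proof}
Differentiating gives $B\partial_tv+B_t(1\otimes C_tv)=0$. Apply the left $F$-linear map $1\otimes\lambda$, and take $v'=-(1\otimes\lambda)\partial_tv$.
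\end{proof}

The {\em support} of a subset of $X\otimes F$ is the least subspace $X'\subseteq X$ such that $X'\otimes F$ contains it. It is spanned by the images of the subset under the maps $1\otimes\lambda$.

We consider triples $(F,D,S)$, where $F$ and $D$ are division $\kk$-algebras and $S$ is a subalgebra of $\Lambda_F\times D$. A {\em step} starts from equations
\begin{equation}\label{eq:step}
dz=r,\qquad zd'=r'
\end{equation}
for an unknown $p\times q$ matrix $z$, where $d,d',r,r'$ are matrices over $S$. We require solutions $z_0$ over $\Lambda_F$ and $\bar z_0$ over $D$, and consecutive pairs $(d,e)$ and $(f,d')$ in standard complexes over $\Lambda_F$. We also require one of the equations to be vacuous. In a {\em column step}, $q=1$, $d'$ is empty and $f=1$. In a {\em row step}, $p=1$, $d$ is empty and $e=1$.

Let $F'$ and $D'$ be the free extensions of $F$ and $D$. Let the columns of $\bar e$ be a basis of the kernel of $d$ over $D$, and the rows of $\bar f$ a basis of the kernel of $d'$ on rows. Put
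\[
z=(z_0+egf,\ \bar z_0+\bar e\bar g\bar f).
\]
Here the entries of $\bar g$ are distinct free variables of $D'$. The entries of $g$ are $g_{kl}=\sum_\theta\theta\otimes t_{\theta,k,l}$, where $\theta$ runs over a homogeneous basis of $U$ and the $t_{\theta,k,l}$ are distinct free variables of $F'$. The result of the step is $(F',D',S\langle z\rangle)$, where $S\langle z\rangle$ is generated by $S$ and the entries of $z$. A {\em tower} is a well-ordered sequence of steps starting from $(\kk,\kk,\kk)$, in which we take unions at limit ordinals.

\begin{proposition}\label{prop:rank}
Let $(F,D,S)$ occur in a tower, and fix $s_1,\dots,s_k\in S$. For homomorphisms $\phi_i:X\to Y$ of test modules, let $\rk_\Lambda A$ and $\rk_DA$ be the ranks of $A=\sum s_i\phi_i$ as a map $X\otimes F\to Y\otimes F$ and as a map $X\otimes D\to Y\otimes D$. (In the second case $S$ acts only on the factor $D$.) Then $\rk_\Lambda A-\rk_DA$ is negligible as a function of $X\oplus Y$.
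\end{proposition}

\begin{proof}
We use induction along the tower. The ranks are equal for $S=\kk$ and do not change when $F$ and $D$ are enlarged, so we need only pass from $S$ to $S\langle z\rangle$. Row rank equals column rank, so by Corollary~\ref{cor:sub} the statement is equivalent to its mirror image. We may thus assume that we have a column step.

Higman's linearisation trick adds a bounded number of copies of $X$ to the source and target, and changes both ranks by the same amount. So we may assume that $Av=A_0v+\phi(zv)$, where $A_0$ involves a fixed finite subset of $S$ and $\phi:X^p\to Y$ is a homomorphism.

Choose either of the two realisations and call it the first. Let $V\subseteq X$ be the submodule generated by the support of $\ker A$ in this realisation. Restrict $A$ to $V$, and let $d$ act on $V^p$. Define
\[
A^+(v,\zeta)=(A_0v+\phi(\zeta),\ d\zeta-rv)\quad\text{on }V\oplus V^p.
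\]
The substitution $\zeta\mapsto\zeta+zv$ shows that, in both realisations,
\begin{equation}\label{eq:plus}
\rk A^+-\rk d=\dim\bigl(A(V)+\phi(\ker d)\bigr)\ge\rk A|_V.
\end{equation}

In the first realisation, \eqref{eq:plus} is an equality up to a negligible error. Indeed, if the first realisation is $\Lambda$, then Lemma~\ref{lem:flanders}, applied to all the variables $t_{\theta,k,1}$, gives $A(V)\supseteq\phi(\im e)$, with $e$ acting on columns over $V$. Now use Lemma~\ref{lem:standard}(4). If the first realisation is $D$, then $A$ commutes with $U$, so the support of its kernel is already equal to $V$. Lemma~\ref{lem:flanders} then gives $A(V)\supseteq\phi(\ker d)$.

By induction, the left side of \eqref{eq:plus} is the same in the two realisations, up to a negligible error. All errors are negligible in $X\oplus Y$ by Corollary~\ref{cor:sub}. So, up to such an error,
\[
\dim\ker_1A=\dim\ker_1A|_V\le\dim\ker_2A|_V\le\dim\ker_2A,
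\]
where the subscript indicates the realisation. Exchanging the two realisations finishes the proof.
\end{proof}

\begin{corollary}\label{cor:rank}
Let $(F,D,S)$ occur in a tower.
\begin{enumerate}
\item If $A,B$ are matrices over $S$ and $\ker A\subseteq\ker B$ over $D$, then the same holds over $\Lambda_F$.
\item The projections $S\to\Lambda_F$ and $S\to D$ are injective.
\item A standard complex with entries in $S$ is exact over $D$.
\end{enumerate}
\end{corollary}

\begin{proof}
Each $\tp_m(X_N)$ is polynomially bounded, so a negligible function of $X_N$ is $o(\dim X_N)$. In (1), it follows that the ranks of $A$ and $\binom AB$ on $X_N\otimes F$ differ by $o(\dim X_N)$. If $Av=0$ and $Bv\ne0$ over $\Lambda_F$, then the right multiples of $v$ show that they differ by at least $\dim X_{N-c}$ for some $c$. This contradicts subexponential growth.

Taking $A=0$ in (1) shows that $S\to D$ is injective. An element which is nonzero in $D$ has $\rk_D=\dim X_N$ on $X_N$, and so is nonzero in $\Lambda_F$. Part (3) follows from Proposition~\ref{prop:rank} and Lemma~\ref{lem:standard}(4), again applied to the $X_N$.
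\end{proof}

\begin{proposition}\label{prop:R}
There are a tower, with union $(F,D,R)$, and a set $\sC$ of standard complexes over $\Lambda=\Lambda_F$ with entries in $R$, such that:
\begin{enumerate}
\item for each $n$, there are complexes in $\sC$ resolving $\Lambda/J_n$ on the right and on the left, with zeroth term $\Lambda$;
\item every matrix over $R$ which presents a tame right or left $\Lambda$-module extends to a complex in $\sC$;
\item if $d$ is a matrix in a complex in $\sC$ and $r$ is a column (respectively, row) over $R$, then $dz=r$ (respectively, $zd=r$) is solvable over $R$ whenever it is solvable over $\Lambda$;
\item for each step of the tower there are invertible matrices $g_1,g_2$ over $\Lambda$ such that $(d,eg_1)$ and $(g_2f,d')$ are consecutive pairs in complexes in $\sC$;
\item the centre of $D$ is $\kk$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $d_1,d_2,\dots$ is a resolution of a tame right module, that $d_0$ is empty, and that $d_0,\dots,d_i$ have entries in the current ring $S$. Perform column steps with $d=d_i$, $e=d_{i+1}$ and $r$, $z_0$, $\bar z_0$ all zero, once for each column of $d_{i+1}$. This adjoins the entries of $d_{i+1}g$ for a square matrix $g$. Modulo $\m$, each column of $g$ consists of new free variables, and so lies in no proper subspace defined over the preceding division ring. Thus $g$ is invertible. Replace $d_{i+1},d_{i+2}$ by $d_{i+1}g,g^{-1}d_{i+2}$, and continue. After countably many steps we have a standard complex with entries in the current ring and with the same $d_0,\dots,d_i$, and we put it in $\sC$. Left modules are treated by row steps.

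Begin by putting the complex consisting of the matrix $1$ in $\sC$, and by applying this procedure with $i=0$ to obtain (1). Then carry out a countable sequence of rounds. In each round, first apply the procedure with $i=1$ to every presentation of a tame module over the ring constructed so far. Then perform a step for every equation as in (3) which is available at that point and solvable over the current $\Lambda_F$, using the neighbouring matrix of the complex as $e$ or $f$. Such an equation is solvable in the current division ring by Corollary~\ref{cor:rank}(2,3). The union satisfies (1)--(4). Finally, a central element of $D$ commutes with a later free variable, and so lies in $\kk$.
\end{proof}

\section{Modules over $R$}\label{sec:modules}

We keep the notation of Proposition~\ref{prop:R}, and view $R$ as a subring of both $\Lambda$ and $D$. Its properties are left-right symmetric, so each result below has a mirror image.

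By Proposition~\ref{prop:R}(2,3), an element of $R$ which is a unit in $\Lambda$ is a unit in $R$. So $R$ is a local domain with maximal ideal $\n=R\cap\m$. By Nakayama's lemma, $M\otimes_R\Lambda\ne0$ for every nonzero finitely generated $R$-module $M$. Call $M$ {\em small} if it is finitely presented and $M\otimes_R\Lambda$ is tame.

\begin{lemma}\label{lem:small}
A small module $M$ has a free resolution belonging to $\sC$. We have $\Tor^R_i(M,\Lambda)=0$ for $i\ge1$, and $\Tor^R_i(M,D)=\Ext_R^i(M,R)=0$ for all $i$. Small modules are noetherian, and are closed under submodules, factors and extensions. The homology over $R$ of any complex in $\sC$, on columns or rows, is small.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:R}(3), a complex in $\sC$ is exact over $R$ wherever it is exact over $\Lambda$. The homological assertions follow from Proposition~\ref{prop:R}(2), Lemma~\ref{lem:standard}(2) and Corollary~\ref{cor:rank}(3). If $M'\subseteq M$ is finitely generated, then $M/M'$ is small. So $M'$ is finitely presented and $M'\otimes_R\Lambda$ embeds in the noetherian module $M\otimes_R\Lambda$. Hence $M'$ is small, and $M$ is noetherian by Nakayama's lemma. Closure under factors and extensions is now clear.
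\end{proof}

Call a right $R$-module $M$ {\em good} if it has a resolution by finitely generated free modules, and
\begin{itemize}
\item $\Tor_i^R(M,D)=0$ and $\Tor_i^R(M,\Lambda)$ is tame for $i\ge1$;
\item $\Ext^i_R(M,R)$ is a small left module for $i\ge2$.
\end{itemize}
Small modules and $R$ itself are good. The long exact sequences give the following.

\begin{lemma}\label{lem:closure}
Let $0\to M_1\to M_2\to M_3\to0$ be exact.
\begin{enumerate}
\item If $M_3$ is good, then $M_1$ is good if and only if $M_2$ is.
\item Suppose that $M_1$ and $M_2$ are good and that $\Ext^1_R(M_1,R)$ is small. If $M_1\otimes_RD\to M_2\otimes_RD$ is injective and $M_1\otimes_R\Lambda\to M_2\otimes_R\Lambda$ has tame kernel, then $M_3$ is good. In particular, a factor of a good module by a small submodule is good. \qed
\end{enumerate}
\end{lemma}

We will prove by induction along the tower that all finitely presented modules are good. So fix a step \eqref{eq:step}, starting from $(F_0,D_0,S)$, and assume that the cokernel over $R$ of every matrix with entries in $S$ is good. Let $Z=\ker d\subseteq R^p$, and let $\hat f=g_2f$ be the matrix over $R$ given by Proposition~\ref{prop:R}(4). Consider a matrix
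\begin{equation}\label{eq:pencil}
A=A_0+\sum_{j=1}^mb_jzc_j:R^s\to R^{s'},
\end{equation}
where $A_0,b_j,c_j$ have entries in $S$. Write $\gamma_{jl}$ for the $l$th row of $\hat fc_j$. The vectors $(\gamma_{jl}v)_j\in D^m$, for all $l$ and all $v\in D^s$ with $Av=0$, have a support in $\kk^m$. After a change of basis in $\kk^m$, which preserves the form \eqref{eq:pencil}, we may assume that this support is spanned by the first $w$ coordinate vectors.

\begin{lemma}\label{lem:key}
If $w\ge1$, then the image of $b_1Z$ in $\coker A$ is small.
\end{lemma}

\begin{proof}
For a left $R$-module $B$, let $E(B)$ be the set of solutions $(v,\zeta_1,\dots,\zeta_w,\eta_{w+1},\dots,\eta_m)$, in columns over $B$, of
\[
d\zeta_j=rc_jv\ \ (j\le w),\qquad c_jv=d'\eta_j\ \ (j>w),\qquad A_0v+\sum_{j\le w}b_j\zeta_j+\sum_{j>w}b_jr'\eta_j=0.
\]
This system has coefficients in $S$. For the rest of the proof $j\le w$. On $E(B)$ define $\beta_j=\zeta_j-zc_jv$ and $\beta=(\beta_j)$, and regard the $\gamma_{jl}$ as functions on $E(B)$. We have $d\beta_j=0$ and $Av+\sum b_j\beta_j=0$. So it is enough to show that $Z^w/\beta(E(R))$ is small.

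Since the cokernel of the system is good, $E(R)$ has a finite set of generators, and these span $E(D)$ and generate $E(\Lambda)$ up to a tame factor. Some $J_n$ kills $\ker d/\im e$ over $\Lambda$. Multiply our generators on the right by right generators of $J_n$ lying in $R$. We obtain a matrix $\kappa$, with $k$ columns, all in $E(R)$, such that $\kappa D^k=E(D)$, the module $E(\Lambda)/\kappa\Lambda^k$ is tame, and
\[
\beta_j\kappa=e\tilde\beta_j
\]
for some matrices $\tilde\beta_j$ over $\Lambda$.

Fix $N\ge2$ and let $X=X_N$. Let $V$ be the image of $E(\Lambda)$ in $E(X\otimes F)$. It is also the image of $E(X_{N'}\otimes F)$ for large $N'$, and so is defined by equations over $F_0$. Let $Y\subseteq X^w$ be the left submodule generated by the supports of the vectors $(\gamma_{jl}(\xi))_j$, for all $l$ and all $\xi\in V\cap\ker\beta$. Let $V'$ be the set of $\xi\in V$ for which all $(\gamma_{jl}(\xi))_j$ lie in $Y\otimes F$. Since $Y\otimes F$ is a left $\Lambda$-module, we may use $f$ in place of $\hat f$ in these definitions. So $V'$ is defined over $F_0$, and Lemma~\ref{lem:flanders}, applied to $\beta$ and the free variables of our step, gives
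\begin{equation}\label{eq:image}
V\cap\ker\beta\subseteq V',\qquad e(Y\otimes F)\subseteq\beta(V').
\end{equation}
Here $e(Y\otimes F)$ is the image of $e$ on columns with entries in $Y\otimes F$. (The lemma is applied over the free extension of $F_0$, and we then extend scalars to $F$.)

Now $V\cap\ker\beta$ is stable under right multiplication by $U$, so $Y$ is a sub-bimodule of $X^w$. Thus $X^w/Y$ is generated by $w$ central elements. Let $\mathfrak a$ be its annihilator in $U$, which is the same on either side. For $i\ge0$ put
\[
G=I_n^i(U/\mathfrak a),\qquad T=I_n^i(X^w/Y),
\]
where $n$ will be chosen below. Multiplication on the $j$th generator gives a map $\tau_j:G\to T$. The $\tau_j$ are jointly injective and jointly surjective, so $\dim G\le w\dim T$ and $T$ is a factor of $G^w$. Consider the maps
\[
B=\sum_j(\beta_j\kappa)\tau_j,\qquad \Gamma=\Bigl(\sum_j(\gamma_{jl}\kappa)\tau_j\Bigr)_l
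\]
from $G^k$ to direct sums of copies of $T$. We estimate the rank of $\Gamma$ on $\ker B$ in both realisations.

Over $\Lambda$, let $(e,e^+)$ be the next consecutive pair. If $B\xi=0$, then $\sum_j\tilde\beta_j\tau_j\xi$ is a column over $T\otimes F$ which is killed by $e$. Suppose that it lies in the image of $e^+$, and lift $\xi$ to $\hat\xi\in(X\otimes F)^k$. Then $\beta\kappa\hat\xi\in e(Y\otimes F)$. By \eqref{eq:image} we get $\kappa\hat\xi\in V'$, and so $\Gamma\xi=0$. Thus the rank of $\Gamma$ on $\ker B$ is at most the dimension of $\ker e/\im e^+$ over $T\otimes F$. By Lemma~\ref{lem:standard}(4), this is negligible in $G$.

Over $D$ we have $\ker\hat f=\im d'$, so every $v\in\ker A$ extends to an element of $E(D)$ on which $\beta$ vanishes. Hence the vectors $(\gamma_{jl}\kappa\xi)_j$, for $\xi\in D^k$ with $\beta\kappa\xi=0$, have support $\kk^w$. Since $D$ has centre $\kk$, they generate $D^w$ as a $D$-bimodule. For any such vector $(a_j)$, the rank of $\sum a_j\tau_j$ is at most the rank of $\Gamma$ on $\ker B$, as we see by restricting $\Gamma$ to $G\otimes\xi D$. Writing the coordinate vectors of $D^w$ as bimodule combinations of these vectors, we obtain
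\[
\dim G\le w\sum_j\rk\tau_j\le C_1\rk_D(\Gamma|_{\ker B}),
\]
where $C_1$ does not depend on $N$, $n$ or $i$.

The rank of $\Gamma$ on $\ker B$ is $\rk\binom B\Gamma-\rk B$, so Proposition~\ref{prop:rank} compares the two estimates. Taking $\epsilon$ small in the definition of negligibility, we find $n$ and $C>1$, independent of $N$ and $i$, such that
\[
\dim G\le C\dim G/I_nG.
\]
We may take $n$ so large that $E(\Lambda)J_n\subseteq\kappa\Lambda^k$. The case $i=0$ shows that $\dim U/\mathfrak a\le C\tp_n(X_N)$, which is bounded by a polynomial in $N$. The general case shows that increasing $i$ by one multiplies $\dim G$ by at most $1-1/C$. So there is $C'$ such that $I_n^i\subseteq\mathfrak a$, and hence $I_n^iX^w\subseteq Y$, whenever $i\ge C'\log N$. For these $i$, \eqref{eq:image} gives, over $\Lambda$,
\[
(\im e)^wJ_n^{i+1}\subseteq\beta\kappa\Lambda^k+\Lambda^{pw}\m^N.
\]
By Lemmas~\ref{lem:standard}(3) and \ref{lem:log}, the finitely presented module $(\im e)^w/\beta\kappa\Lambda^k$ is tame.

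Finally, $\coker d$ is good, so $Z$ is finitely presented and $Z\otimes_R\Lambda\to\Lambda^p$ has tame kernel. Since $\ker d/\im e$ is tame, it follows that $Z^w/\beta\kappa R^k$ is small. So is its factor $Z^w/\beta(E(R))$.
\end{proof}

\begin{lemma}\label{lem:terminal}
If $w=0$, then $\coker A$ is good.
\end{lemma}

\begin{proof}
Let $M$ be the factor of $R^{s'}\oplus(R^q)^m$ by the elements $(\sum_jb_jr'\eta_j,(-d'\eta_j)_j)$, and define $\pi:R^s\to M$ by $\pi(v)=(A_0v,(c_jv)_j)$. Both $M$ and $\coker\pi$ are presented over $S$, so they are good, and so is $\im\pi$. The substitution $(a,(a_j))\mapsto(a+\sum b_jza_j,(a_j))$ gives an isomorphism
\[
M\cong R^{s'}\oplus(\coker d')^m,
\]
under which the first component of $\pi$ is $A$. Now $\Ext^1_R(\coker d',R)$ embeds in the row homology of a complex in $\sC$, and so is small. Therefore $\Ext^1_R(M,R)$ is small, and so is $\Ext^1_R(\im\pi,R)$.

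As $w=0$, the equation $Av=0$ implies $\hat fc_jv=0$ for all $j$. This holds over $D$, hence over $R$, and over $\Lambda$ by Corollary~\ref{cor:rank}(1). So over each of these rings, $\pi(\ker A)$ lies in $(\ker\hat f/\im d')^m$. This module is zero over $D$, small over $R$, and tame over $\Lambda$.

It follows that $\im A$ is a factor of $\im\pi$ by a small submodule. So $\im A$ is good and $\Ext^1_R(\im A,R)$ is small. Since $\coker\pi$ is good, it also follows that $(\im\pi)\otimes_RD\to D^{s'}$ is injective and that $(\im\pi)\otimes_R\Lambda\to\Lambda^{s'}$ has tame kernel. The same is then true with $\im A$ in place of $\im\pi$, and Lemma~\ref{lem:closure}(2) applies to $\im A\subseteq R^{s'}$.
\end{proof}

\begin{proposition}\label{prop:good}
Every finitely presented right or left $R$-module is good.
\end{proposition}

\begin{proof}
Matrices over $\kk$ have free cokernels, and there is nothing to prove at limit ordinals. So consider the step fixed above. By linearisation, every matrix over $S\langle z\rangle$ has the same cokernel as some matrix \eqref{eq:pencil}. We argue by induction on $m$, the case $m=0$ being our assumption on $S$.

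By Lemma~\ref{lem:terminal} we may assume that $w\ge1$. Let $M'$ be the factor of $\coker A$ by the image of $b_1Z$. By Lemmas~\ref{lem:key} and \ref{lem:closure}(1), it suffices to show that $M'$ is good. The matrices
\[
\tilde A=\begin{pmatrix}A_0+\sum_{j\ge2}b_jzc_j&b_1\\-rc_1&d\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}A&b_1\\0&d\end{pmatrix}
\]
differ by a column operation, so there is an exact sequence $0\to M'\to\coker\tilde A\to\coker d\to0$. The last term is good by assumption and the middle term by induction on $m$. Hence $M'$ is good.
\end{proof}

\section{Ideals of $R$}\label{sec:ideals}

We now show that $R$ is noetherian. Proposition~\ref{prop:good} reduces this to a bound on chains of reflexive right ideals, which we obtain from the growth of $U$.

By Proposition~\ref{prop:good}, $D$ is flat over $R$ on both sides. So $R^2$ does not embed in $R$, and $R$ is an Ore domain. Let $Q$ be its quotient division ring. For a nonzero right ideal $I$ put $I^*=\{q\in Q\mid qI\subseteq R\}$ and $I^{**}=\{a\in Q\mid I^*a\subseteq R\}$.

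\begin{lemma}\label{lem:reflexive}
If $I\ne0$ is a finitely generated right ideal, then $I^{**}/I$ is small. If $0\ne a\in R$, then $a\Lambda\cap R=aR$.
\end{lemma}

\begin{proof}
We have $I^{**}/I\cong\Ext^2_R(\operatorname{Tr}I,R)$, where the Auslander transpose $\operatorname{Tr}I$ is a finitely presented left module. This gives the first claim.

Let $b\in a\Lambda\cap R$ and let $M=(aR+bR)/aR$. Since $R/(aR+bR)$ is good, $M$ is finitely presented and the map $M\otimes_R\Lambda\to\Lambda/a\Lambda$ has tame kernel. This map is zero, so $M$ is small. By Lemma~\ref{lem:small} we have $\Hom_R(M,R)=\Ext^1_R(M,R)=0$, so $\Hom_R(M,R/aR)=0$ and $M=0$.
\end{proof}

For $0\ne a\in\Lambda$, let $\ord a$ be the degree of its lowest nonzero component.

\begin{lemma}\label{lem:growth}
Let $a,b\in\Lambda$, with $a\ne0$ and $b\notin a\Lambda$. There is $c$ such that for all $N\ge c$,
\[
\dim_F\frac{b\Lambda+a\Lambda+\m^N}{a\Lambda+\m^N}\ge u_{N-c}.
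\]
\end{lemma}

\begin{proof}
Let $\xi_1,\xi_2,\dots$ be a homogeneous basis of $L$, and let $B=F[\xi_1,\xi_2,\dots]$ be the polynomial ring in central variables. Let $\sigma(a)\in B$ be the Poincar\'e--Birkhoff--Witt symbol of the lowest component of $a$. The map $\sigma$ is multiplicative. If $\sigma(b)\in\sigma(a)B$, then subtracting an element of $a\Lambda$ from $b$ either raises $\ord b$ or lowers the degree of $\sigma(b)$. As $a\Lambda$ is closed and $b\notin a\Lambda$, this process stops. So we may assume that $\sigma(b)\notin\sigma(a)B$.

Choose $r$ with $\sigma(a),\sigma(b)\in B_0=F[\xi_1,\dots,\xi_r]$, and consider $q=\sigma(a)^{-1}\sigma(b)$ in $F(\!(\xi_1)\!)\cdots(\!(\xi_r)\!)$. Suppose that for every $j\le r$ we have $q\phi_j\in B_0$ for some nonzero $\phi_j\in B_0$ not involving $\xi_j$. Then $q$ is killed by a power of each $\partial/\partial\xi_j$. Since the characteristic is zero, $q\in B_0$, a contradiction. So there is $j$ such that $\sigma(b)\phi\notin\sigma(a)B$ for all nonzero $\phi\in B_0$ not involving $\xi_j$. Comparing coefficients in the remaining variables, the same holds for all such $\phi\in B$.

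Let $c=\ord b+1$. As $\theta$ runs over the ordered monomials of degree at most $N-c$ which do not involve $\xi_j$, the elements $b\theta$ are therefore linearly independent modulo $a\Lambda+\m^N$. The number of these monomials is $\sum_{0\le i<\deg\xi_j}u_{N-c-i}\ge u_{N-c}$.
\end{proof}

\begin{proposition}\label{prop:noeth}
The ring $R$ is left and right noetherian.
\end{proposition}

\begin{proof}
Let $0\ne a\in R$, and let $aR\subseteq\mathfrak b_0\subseteq\dots\subseteq\mathfrak b_k$ be right ideals whose duals $\mathfrak b_i^*$ are distinct. We claim that $k\le\ord a$. For $1\le i\le k$ choose $a_i^{-1}b_i\in\mathfrak b_{i-1}^*\smallsetminus\mathfrak b_i^*$, with $a_i,b_i\in R$. Then $b_i\mathfrak b_{i-1}\subseteq a_iR$, while $b_i\mathfrak b_i\not\subseteq a_i\Lambda$ by Lemma~\ref{lem:reflexive}. Left multiplication by $b_i$ gives a map
\[
(\mathfrak b_i\Lambda+\m^N)/(\mathfrak b_{i-1}\Lambda+\m^N)\to\Lambda/(a_i\Lambda+\m^N).
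\]
By Lemma~\ref{lem:growth}, there is $c$ such that each of these $k$ maps has rank at least $u_{N-c}$ for large $N$. Hence
\[
k\,u_{N-c}\le\dim_F\Lambda/(a\Lambda+\m^N)=u_{N-1}+\dots+u_{N-\ord a}\le(\ord a)\,u_N,
\]
and the claim follows from \eqref{eq:folner}.

So in an ascending chain of nonzero finitely generated right ideals, the duals are eventually constant. From some term $I$ onwards, the chain therefore lies between $I$ and $I^{**}$. By Lemmas~\ref{lem:reflexive} and \ref{lem:small}, the module $I^{**}/I$ is noetherian, so the chain stops. Thus $R$ is right noetherian, and by symmetry it is left noetherian.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\kk$ be a field of characteristic zero. There is a $\kk$-algebra $R$ which is a left and right noetherian local domain, with maximal ideal $\n$ and residue division ring $K$, such that:
\begin{enumerate}
\item $R$ has a chain of completely prime ideals $\n=P_1\supsetneq P_2\supsetneq\cdots$ with zero intersection. In particular, the left, right and classical Krull dimensions of $R$ are infinite.
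\item On either side, $\sum_i\dim_K(\n^i/\n^{i+1})t^i=\prod_{i\ge1}(1-t^i)^{-(2i+4)}$. In particular, the Hilbert--Samuel function of $R$ is not bounded by a polynomial.
\item On either side, $\Ext^i_R(K,R)=0$ for all $i$, and there are finitely generated $R$-modules of every finite projective dimension.
\end{enumerate}
\end{theorem}

\begin{proof}
We take the ring $R$ above, which is noetherian by Proposition~\ref{prop:noeth}.

(1) The ideal $P_n=R\cap J_n$ is completely prime because $\Lambda/J_n$ is a domain. By Proposition~\ref{prop:R}(1) we have $P_n\Lambda=J_n$, so the $P_n$ are distinct. They intersect in zero since $J_n\subseteq\m^n$.

(2) We have $\n\Lambda=\m=\Lambda\n$, so $\n^N\Lambda=\m^N$. The module $K$ is small, with $K\otimes_R\Lambda=F$ and $\Tor_1^R(K,\Lambda)=0$. So $-\otimes_R\Lambda$ preserves the length of a module of finite length, and $R/\n^N$ has length $\dim_F\Lambda/\m^N=u_0+\dots+u_{N-1}$.

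(3) The vanishing follows from Lemma~\ref{lem:small}. The dual of a resolution of the left module $K$ by finitely generated free modules is therefore an exact sequence $0\to G_0\to G_1\to\cdots$ of free right modules. For $i\ge1$, the module $M=\coker(G_{i-1}\to G_i)$ has projective dimension at most $i$, and $\Ext_R^i(M,R)\cong K\ne0$.
\end{proof}

\begin{remark}
The ring $R$ is built from power series with noncommuting generic coefficients, and the construction gives no grading on it. So Theorem~\ref{thm:main} does not decide whether a noetherian connected graded algebra over a field must have finite Gelfand--Kirillov dimension.
\end{remark}

\end{document}
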